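\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\ii{\mathrm{i}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\rr{\mathsf{r}}
\def\sa{\mathsf{a}}
\def\bb{\mathsf{b}}
\def\pp{\mathsf{p}}
\def\ee{\mathbf{e}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}

\title[Superhyperbolic motions]{Superhyperbolic motions and their growth in the planar $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A solution of the Newtonian $N$-body problem is superhyperbolic if it is defined for all forward time and its size $R(t)$ satisfies $R(t)/t\to\infty$. This final motion appears in the alternative of Marchal and Saari and has no counterpart for three bodies. Examples without collisions were known only for four bodies with special masses.

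We prove that superhyperbolic motions exist in the plane for every $N\ge4$, all positive masses and all values of the energy and the angular momentum. We also determine how they can grow: up to bounded rescalings of time, the possible functions $R$ are exactly the convex superlinear ones.

In our solutions a binary travels back and forth between two receding bodies. Between two journeys it waits, for as long as we wish, near the parabolic infinity of a three-body subsystem. The construction rests on a general theorem on three-body scattering, which we obtain from the precession of orbits close to very eccentric Euler solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The problem of final motions asks for the possible behaviours, as $t\to\infty$, of the solutions of
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad i=1,\dots,N,
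\end{equation}
which are defined for all forward time. The first quantity to understand is the size of the system, $R(t)=\max_{i,j}|q_i(t)-q_j(t)|$. In each of the classes found by Chazy~\cite{Chazy} for three bodies, $R$ grows at most linearly. For arbitrary $N$, Marchal and Saari~\cite{MS} proved that
\begin{equation}\label{alternative}
\text{either}\quad q_i(t)=A_it+O(t^{2/3})\ \text{ for all } i,\qquad\text{or}\quad R(t)/t\to\infty,
\end{equation}
where the $A_i$ are constant vectors. Motions of the second kind are called \emph{superhyperbolic}.

Many motions of the first kind are known. Baldom\'a, Fontich and Mart\'in~\cite{BFM}, whose work is our starting point, obtained parabolic-bounded motions for any number of bodies from the invariant manifolds of parabolic tori at infinity. Hyperbolic, parabolic and hyperbolic-parabolic motions have been constructed by variational methods~\cite{MV,PT}. For oscillatory motions of three bodies see~\cite{GMPS} and its references.

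Far less is known about the second kind, which requires a binary that shrinks without bound and gives its energy to the other bodies in infinitely many encounters. Saari and Xia~\cite{SX}, building on Mather and McGehee~\cite{MM}, found such motions for four bodies on a line, but these have infinitely many regularized collisions. The only true solutions we know of are due to Huang and Xue~\cite{HX}. They have four bodies, two of the masses are equal, the other two lie in a suitable open set, and some non-degeneracy conditions are checked numerically. Their growth can be made arbitrarily fast. Huang and Xue stress that the difficulty is to slow the process down, so that the encounters do not accumulate in finite time as they do in~\cite{Xia,Xue,GHX}. They could not do so in the models of~\cite{Xue,GHX}.

In this paper we settle, for all $N$ and all masses, whether superhyperbolic motions exist and how they grow.

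\begin{claim}[after Theorems~\ref{thm:existence} and~\ref{thm:convex}]
Let $N\ge4$ and let the masses be any positive numbers. For every convex function $f$ with $f(t)/t\to\infty$, the planar $N$-body problem has a solution without collisions such that
\[
f(t/K)\le R(t)\le f(Kt)
\]
for some constant $K$ and all large $t$. Conversely, every superhyperbolic motion satisfies these inequalities for some such $f$.
\end{claim}

For instance, four equal masses can expand like $t\log\log t$, like $t^{p}$ for any $p>1$, or faster than any given function. They can also alternate between these regimes.

The solutions look as follows. Two bodies recede in opposite directions and a binary travels between them, as in~\cite{GHX}. In contrast with that model, the binary is elongated along the line of motion and no symmetry of the masses is needed. When the binary reaches one of the two bodies, the triple passes close to a triple collision and leaves it on a nearly parabolic orbit. The length of this excursion is at our disposal, and this is what slows the process down. When the triple collapses again, it throws the binary towards the other body with a larger speed. The remaining $N-4$ bodies stay away from the line.

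The proof has two parts. The first is a result on three bodies, Theorem~\ref{thm:three}. For all masses, collinear ejection orbits provide the required speeds. To use them in the plane one has to avoid collisions, aim the binary, and keep the transverse oscillations from growing relative to the shrinking binary. We achieve all three by letting the triple make a large number of turns near an Euler solution with small angular momentum. The transverse oscillation makes the ellipse precess, and the amount of precession is our aiming device. Near the edge of an interval of parametric resonance the oscillation moves on very thin ellipses, and this lets the exit from one encounter be matched with the entrance to the next, as in a transition chain~\cite{Arnold}. All the non-degeneracy conditions are proved by hand. The second part joins infinitely many encounters by a topological argument in the spirit of Easton's windows~\cite{Easton}. It needs no estimates on derivatives, and for this reason it is uniform in the length of the excursions.

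Several ingredients come from earlier work. The blow-up of triple collision and the way of finding collinear collision orbits by varying the phase of the binary go back to~\cite{McG74,MM}. The use of a small angular momentum to pass near triple collision, and of the spiralling at the Euler configuration, is Moeckel's~\cite{Moeckel}. The linearized equation along Euler solutions has been studied in~\cite{MeS,MSS,HO,ZL}. We use the analyticity of the invariant manifolds of parabolic infinity, proved by McGehee~\cite{McG73} and extended to tori in~\cite{BFM}. The converse statement in the Claim is a short application of the convex functions of many-body scattering theory~\cite{Graf,Der,Yafaev}.

Section~\ref{sec:statements} contains the notation and the statements. In Section~\ref{sec:Nbody} we prove the results on $N$ bodies, assuming Theorem~\ref{thm:three}. That theorem is proved in Sections~\ref{sec:collinear} and~\ref{sec:planar}, which deal with collinear orbits and with orbits of small angular momentum, respectively.

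\section{Statement and main results}\label{sec:statements}

\subsection{Notation}\label{sec:notation}
\begin{itemize}
\item We identify the plane with $\C$. The letter $K$ denotes positive constants which may change from line to line, and $g\asymp f$ means $f/K\le g\le Kf$.
\item We write $g\simeq f$ if $f(t/K)\le g(t)\le f(Kt)$ for some $K$ and all large $t$. If $f$ is convex and $f(t)/t\to\infty$, then $f(t)/t$ is eventually increasing. Hence constant factors in front of $f$ can be absorbed in $K$.
\item A real function on a subset of a product of intervals $[-1,1]$ \emph{changes sign with} the coordinate $w_i$ if it is positive wherever $w_i=1$ and negative wherever $w_i=-1$, or the other way round.
\end{itemize}

For three bodies $1,2,3$ we put $M=m_1+m_2$, $\mu=m_1m_2/M$ and
\[
x=q_2-q_1,\qquad y=\Big(\frac{Mm_3}{M+m_3}\Big)^{1/2}\Big(q_3-\frac{m_1q_1+m_2q_2}{M}\Big)=\rr e^{\ii\theta}.
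\]
The energy, angular momentum and eccentricity vector of the binary are
\[
h=\mu\Big(\frac{|\dot x|^2}{2}-\frac M{|x|}\Big),\qquad G=\Im(\bar x\dot x),\qquad \ee=-\frac{\ii G\dot x}{M}-\frac{x}{|x|}.
\]
If $\ddot x=-Mx/|x|^3+F$, then
\begin{equation}\label{gauss}
\dot h=\mu\,\Re(\bar F\dot x),\qquad \dot G=\Im(\bar xF),\qquad M\dot\ee=-\ii(GF+\dot G\dot x).
\end{equation}
On compact sets where $h<0$, $G\neq0$ and $\ee\ne0$, the mean anomaly $\ell$ satisfies $\dot\ell=\nu|h|^{3/2}+O(|F|)$, with a constant $\nu>0$. When $|x|\ll\rr$, the energy and angular momentum of the triple are
\begin{equation}\label{EC}
E=h+\frac{|\dot y|^2}{2}-\frac{\kappa}{\rr}+O\Big(\frac{|x|^2}{\rr^3}\Big),\qquad C=\mu G+\Im(\bar y\dot y),
\end{equation}
with a constant $\kappa>0$. Finally,
\[
z=\big(G\sqrt{|h|},\ \arg(-\ee\,\bar y)\big)\in\R^2
\]
is invariant under rotations and scalings. It vanishes when the bodies move on a line in the order $1,2,3$.

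\subsection{Results for $N$ bodies}

\begin{theorem}[Existence]\label{thm:existence}
Let $N\ge4$ and $m_1,\dots,m_N>0$. Let $f:[0,\infty)\to\R$ be convex with $f(t)/t\to\infty$. Then~\eqref{newton} has a planar solution, defined and free of collisions for all $t\ge0$, such that $R\simeq f$. Its energy and angular momentum, in the frame of the center of mass, can be prescribed arbitrarily.
\end{theorem}

\begin{theorem}[Convexity]\label{thm:convex}
For every superhyperbolic solution of~\eqref{newton}, in any dimension, there is a convex function $f$ with $f(t)/t\to\infty$ such that $R\asymp f$ for large $t$. In particular $R\simeq f$.
\end{theorem}

Linear growth is realized by hyperbolic motions. Together with~\eqref{alternative}, the two theorems therefore give all growth types beyond the parabolic one.

\begin{corollary}
Let $N\ge4$ and fix any positive masses. A solution defined for all forward time satisfies either $R=O(t^{2/3})$, or $R\simeq f$ for a convex function $f$ tending to $+\infty$. Every such $f$ occurs in the plane.
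\end{corollary}

\begin{remark}
If $f(2t)\le Kf(t)$ for large $t$, Theorem~\ref{thm:existence} gives $R\asymp f$.
\end{remark}

\subsection{Results for three bodies}

Let $E=-1$. We regularize the collisions of the bodies $1$ and $2$ by the Levi-Civita change $x=\zeta^2$, $dt=|x|\,d\hat t$, after which $h$, $G$ and $\ee$ are analytic.

Fix a large $L_0$. An \emph{outgoing tail} is a piece of orbit which starts at a point with $\rr=L_0$, $\dot\rr>0$, $h\le-1/2$ and $|z|+|C|$ small, and ends at the first time $t^+$ at which $\dot\rr=0$. If there is no such time, $t^+=\infty$. \emph{Incoming tails} are defined by reversing time.

\begin{lemma}\label{lem:tail}
Along an outgoing tail, $(h,z,\theta)$ has a limit $(h^+,z^+,\theta^+)$ as $t\to t^+$. It depends continuously on the initial point, and
\[
|h-h^+|\le K\rr^{-3/2},\qquad |z-z^+|+|\theta-\theta^+|\le K\rr^{-1/2}(|z|+|C|).
\]
If $t^+<\infty$, then $h^+\ge-1+\kappa/(2\rr(t^+))$. Otherwise $\rr\to\infty$ and $|\dot y|^2/2\to-1-h^+$.
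\end{lemma}

\begin{proof}
While $h\le-1/2$, the quantities $|hx|$, $|x\dot x|$ and $G$ are bounded. Then~\eqref{EC} gives $h\le-1+K/\rr$, so the inequality persists. We have $|F|\le K|x|\rr^{-3}$ and $|\Im(\bar xF)|\le K|x|\,|\Im(\bar xy)|\,\rr^{-4}$. The point $x$ lies on an ellipse with minor axis at most $K|G|$, whose major axis makes an angle at most $|z|$ with $y$. Thus $|\Im(\bar xy)|\le K|z|\rr$. By~\eqref{gauss} and~\eqref{EC},
\[
|\dot h|\le K\rr^{-3},\qquad |\dot z|+|\dot\theta|\le K\rr^{-2}(|z|+|C|).
\]
Moreover $\ddot\rr=-\kappa\rr^{-2}+O(\rr^{-3})$, so that
\begin{equation}\label{radial}
-2\kappa\,\rr^{-2}\le\ddot\rr\le-\tfrac12\kappa\,\rr^{-2}.
\end{equation}
By the left inequality, $\dot\rr$ decreases by at most $2(\kappa/\rr(t))^{1/2}$ between $t$ and $t^+$. The right one then gives
\begin{equation}\label{integral}
\int_t^{t^+}\rr^{-2}\le K\rr(t)^{-1/2}.
\end{equation}
The estimates follow from Gronwall's lemma, and the last two assertions from~\eqref{EC} and~\eqref{radial}. Continuity is clear where $t^+<\infty$, and follows from the estimates where $t^+=\infty$.
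\end{proof}

Thus a tail is hyperbolic, parabolic or returning according to whether $h^+<-1$, $h^+=-1$ or $h^+>-1$. The limits along an incoming tail are denoted by $(h^-,z^-,\theta^-)$.

An \emph{arc} is a piece of orbit made of an incoming tail, a compact piece and an outgoing tail. It is \emph{regular} if it has no collisions and the limits of $G$ at both ends are not zero. A family of arcs is continuous if the initial point and the duration of the compact piece are continuous.

In the next theorem, the first arc turns a hyperbolic arrival into a nearly parabolic excursion, and the second one turns the return from such an excursion into a hyperbolic departure.

\begin{theorem}[Controlled scattering]\label{thm:three}
Assume $m_3\ge\max(m_1,m_2)$. There is a countable set such that, for all $h_*^-,h_*^+<-1$ outside it and all $A>1$, one can find
\begin{itemize}
\item ellipses $\E^-,\E^+\subset\R^2$ centered at $0$, each with one semi-axis larger than $A$ and the other smaller than $1/A$,
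\item closed countable sets $Z^\pm\subset\E^\pm$,
\end{itemize}
with the following property. Let $p^\pm:[-1,1]\to\E^\pm\setminus Z^\pm$ be continuous and let $\delta>0$. For every small enough $\epsilon>0$ there are two continuous families of regular arcs $\gamma_1(w)$, $\gamma_2(w)$, $w\in[-1,1]^{10}$, whose data $h_j^\pm,z_j^\pm,\theta_j^\pm,C_j$ satisfy:
\begin{enumerate}
\item $|z_1^--\epsilon p^-(w_9)|<\delta\epsilon$ and $|z_2^+-\epsilon p^+(w_{10})|<\delta\epsilon$.
\item The functions
\begin{gather*}
g_1=h_1^--h_*^-,\qquad g_2=h_1^++1,\qquad g_3=h_2^-+1,\qquad g_4=h_2^+-h_*^+,\\
g_5=C_1-C_2,\qquad (g_6,g_7)=z_1^+-z_2^-,\qquad g_8=\theta_1^+-\theta_1^-+\theta_2^+-\theta_2^-,
\end{gather*}
with $g_8$ taken in $(-\pi,\pi]$, are smaller than $\delta$ in absolute value, and $g_i$ changes sign with $w_i$.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{sec:proofthree}.

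\section{Superhyperbolic motions in the planar $N$-body problem}\label{sec:Nbody}

Fix the masses and the values of the energy and the angular momentum. We will prove the following statement, in which $D_n$ is roughly the time between two consecutive arrivals of the binary.

\begin{proposition}\label{prop:durations}
There are $\lambda_*>1$ and $t_0>0$ with the following property. Let $D_0\ge2t_0$, $D_{n+1}\ge D_n/2$ and $\sum D_n=\infty$. Then there are a planar solution on $[t_0,\infty)$, free of collisions and with the given integrals, and times $t_n$, such that $t_{n+1}-t_n\asymp D_n$ and, for large $t$,
\[
R(t)\asymp\int_{t_0}^t\mathcal V,\qquad\text{where } \mathcal V=\lambda_*^n\text{ on }[t_n,t_{n+1}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $f'$ be the right derivative and $\tau_n=\inf\{t\ge1: f'(t)\ge\lambda_*^n\}$. This sequence is non-decreasing and tends to infinity. Take $D_0=2t_0+\tau_1$ and $D_n=D_{n-1}/2+\tau_{n+1}-\tau_n$. The sum $D_0+\dots+D_{n-1}$ lies between $2t_0+\tau_n$ and twice this number. Hence $t_n\asymp\tau_n$, which gives
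\[
f'(t/K)/\lambda_*\le\mathcal V(t)\le f'(Kt)
\]
for large $t$. Integrating we obtain $R\simeq f$. A translation of time preserves this relation.
\end{proof}

\subsection{A topological lemma}

\begin{lemma}\label{lem:miranda}
Let $\mathcal Z_0$ be a countable product of intervals $[-1,1]$. For $i\ge1$, let $\G_i:\mathcal Z_{i-1}\to\R$ be continuous and $\mathcal Z_i=\G_i^{-1}(0)$. If each $\G_i$ changes sign with some coordinate, and these coordinates are all different, then $\bigcap_i\mathcal Z_i\ne\emptyset$.
\end{lemma}

\begin{proof}
By Tietze's theorem we extend $\G_i$ first to the two corresponding faces, with values in the appropriate closed half-lines, and then to $\mathcal Z_0$. The Poincar\'e--Miranda theorem gives a common zero of the first $i$ extensions, and this point lies in $\mathcal Z_i$. The sets $\mathcal Z_i$ are compact and nested.
\end{proof}

Each equation only has to be defined where the previous ones hold. This will allow us to work with true orbits throughout.

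\subsection{Coordinates and choice of the constants}

Let $1,2$ be the two lightest bodies. We call the bodies $j\ge5$ \emph{spectators}. The $n$-th triple is $(1,2,3)$ for even $n$ and $(2,1,4)$ for odd $n$. Theorem~\ref{thm:three} applies to both.

Let $Y_n$ be the vector from the remaining one of the first four bodies to the center of mass of the $n$-th triple, multiplied by the square root of the corresponding reduced mass. Let $x,y_n$ be the Jacobi vectors of the triple, as in Section~\ref{sec:notation}. For odd $n$ we change the sign of the three vectors. Then $x=q_2-q_1$ for all $n$, and
\begin{equation}\label{wedge}
Y_{n+1}=\cos\chi\,Y_n+\sin\chi\,y_n,\qquad y_{n+1}=\sin\chi\,Y_n-\cos\chi\,y_n,
\end{equation}
where $\chi\in(0,\pi/2)$ is given by $\cos^2\chi=m_3m_4/((M+m_3)(M+m_4))$. For $\chi<\psi<\pi/2$ we define
\[
\lambda(\psi)=\frac{\cos(\psi-\chi)}{\cos\psi},\qquad \Lambda(\psi)=\frac{\sin\psi}{\sin(\psi-\chi)},\qquad
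\Phi(\psi)=\frac{\nu\sin\chi}{\sqrt2\,\sin(\psi-\chi)\cos^2\psi}.
\]
They will measure the gain of speed, the gain of size and the advance of $\ell$ in one journey. Note that $\Lambda>1$ and that $\Lambda\lambda^2/\Phi$ is a multiple of $\sin\psi\cos^2(\psi-\chi)$. So there is a compact interval $I$, close to $\pi/2$, on which
\begin{equation}\label{interval}
\lambda\ge4\Lambda,\qquad \Phi'>0,\qquad \big|(\log(\Lambda\lambda^2/\Phi))'\big|\le\tfrac12(\log\Phi)'.
\end{equation}
We choose $\psi_*$ in the interior of $I$ such that Theorem~\ref{thm:three} applies, for both triples, to
\[
h_*^+=-\cos^{-2}\psi_*,\qquad h_*^-=-\cos^{-2}(\psi_*-\chi),
\]
and we put $\lambda_*=\lambda(\psi_*)$, $\Lambda_*=\Lambda(\psi_*)$.

Next we choose ellipses $\E_n^\pm$, depending only on the parity of $n$. Take any pair $\E_1^\pm$ given by the theorem. Take $\E_0^\pm$ with $A$ so large that, for all $a\in[1,2]$, the ellipse $a\E_0^\pm$ has points inside and outside $\E_1^\mp$. Two concentric ellipses in this position meet transversally. The direction of an intersection point determines $a$, so for all but countably many $a$ these points avoid the exceptional sets. We fix such an $a$ and replace $\E_0^\pm$ by $a\E_0^\pm$, which amounts to changing $\epsilon$ into $a\epsilon$ for the even triple.

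Let $p_n^+$ and $p_{n+1}^-$ parametrize short pieces of $\E_n^+$ and $\E_{n+1}^-$ centered at an intersection point. By transversality there is a matrix $P_n$ such that $P_n(p_n^+(s)-p_{n+1}^-(s'))$ is within $1/4$ of $(s,s')$. We now fix a small $\delta$, a small $\epsilon$, and the families of arcs. We denote by $w^n\in[-1,1]^{10}$ the parameter used for the $n$-th triple. Then
\begin{equation}\label{zmatch}
\big|\epsilon^{-1}P_n\big(z_2^+(w^n)-z_1^-(w^{n+1})\big)-(w_{10}^n,w_9^{n+1})\big|\le1/2 .
\end{equation}

Two large constants remain to be chosen, first $L$ and then $V_0$. Until the end of the construction:
\begin{itemize}
\item $K$ is independent of $L$ and $V_0$;
\item the constants in $O(\cdot)$ may depend on $L$, but not on $V_0$;
\item $o(1)$ is a quantity which is as small as we wish if $L$, and then $V_0$, are large.
\end{itemize}
All estimates are uniform in $n$, in the parameters and in the sequence $(D_n)$. By compactness, a function $g_i+o(1)$ still changes sign with $w_i$.

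Let $\hat\gamma_j(w)$ be the point of the incoming tail of $\gamma_j(w)$ with $\rr=L$, or the far end of that tail if there is no such point. The latter can only happen for $j=2$. The point $\hat\gamma_j(w)$ is continuous in $w$. We denote by $\hat h_j=h_j^-+o(1)$, $\hat z_j=z_j^-+o(1)$ and $\hat\ell_j$ the values of $h,z,\ell$ there. We choose continuous real determinations of $\hat\ell_j$, and also of $\ell$ at the beginning of the outgoing tails. On the section $\{E=-1,\ \rr=L,\ \dot\rr<0\}$, the values of $h,z,C$ and $\ell\bmod 2\pi$ determine the state up to a rotation.

\subsection{Preliminary reductions}

Let $\phi_0$ be a smooth function on the plane with $\phi_0(q)=1/|q|$ for $|q|\ge1/2$. For every pair of bodies which contains a spectator, we replace $1/|q_i-q_j|$ in the potential by $t^{-1}\phi_0((q_i-q_j)/t)$. We will check at the end that our solution is not affected by this change.

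We take $t_0=V_0$ and the following initial condition, which depends continuously on $w^0$.
\begin{itemize}
\item The spectators have $q_j=\ii jt_0$ and $\dot q_j=\ii j$.
\item The center of mass $q_c$ of the first four bodies is at rest at the origin.
\item The triple number $0$ is in the state $\hat\gamma_1(w^0)$, scaled to have energy $-V_0^2$ and rotated so that $y_0>0$.
\item $Y_0=V_0t_0$, and $\dot Y_0$ is the vector with positive real part that gives the prescribed energy and angular momentum.
\end{itemize}

The modified forces are $O(\max(t,|q_i-q_j|)^{-2})$, and the partial derivative of the potential with respect to $t$ is $O(t^{-2})$. Therefore, as long as the solution exists, $\dot q_c$ and the velocities of the spectators change by $O(1/t_0)$, and the total energy is bounded. The torque about $q_c$ on the first four bodies is $O(1/t)$. If $H_4$ and $C_4$ are the energy and angular momentum of these four bodies relative to $q_c$, we obtain
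\begin{equation}\label{apriori}
q_j=t(\ii j+o(1)),\qquad q_c=t\,o(1),\qquad H_4=O(1),\qquad C_4=O(\log t).
\end{equation}

\subsection{The inductive step}

The $n$-th stage begins at a time $t_n$. We write the energy of the $n$-th triple at that time as $-V_n^2$. The \emph{local units} are obtained by multiplying lengths by $V_n^2$ and times by $V_n^3$, so that this energy becomes $-1$. Let $Y_n(t_n)=\rho_ne_n$ in local units, with $|e_n|=1$. The nominal values of $|Y_n|$, in local units, before and after the excursion are
\[
\bar\rho_0=V_0^3t_0,\qquad \bar\rho_n'=(V_0\lambda_*^n)^3D_n,\qquad \bar\rho_{n+1}=\Lambda_*\lambda_*^2\,\bar\rho_n'.
\]
By~\eqref{interval} and the hypotheses on $D_n$ we have $\bar\rho_n'\ge2\bar\rho_n$. We put
\[
b_n=\log(\rho_n/\bar\rho_n),\qquad \sigma_n=V_n^{-1}V_0^{-1/2}.
\]

We apply Lemma~\ref{lem:miranda} to the set of sequences $(w^n)_{n\ge0}$, imposing ten equations at each stage. The induction hypothesis is that the following holds wherever the equations of the previous stages are satisfied.
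\begin{enumerate}
\item[(H1)] The solution exists up to a time $t_n$, which is continuous in the parameters. At that time the $n$-th triple is, in local units and up to a rotation, in the state $\hat\gamma_1(w^n)$.
\item[(H2)] At that time $|Y_n|$ is increasing and $y_n/|y_n|=e_n+o(1)$.
\item[(H3)] For every $m<n$ there is $\psi_m\in I$ such that, in the original units,
\begin{gather*}
V_{m+1}=V_m\lambda(\psi_m)(1+O(\sigma_m)),\qquad e_{m+1}=e_m+O(\sigma_m),\\
|\psi_m-\psi_*|\le K|b_m|+O(\sigma_m),\qquad |b_{m+1}|\le\tfrac12|b_m|+O(\sigma_m),\\
|Y_{m+1}(t_{m+1})|-|Y_m(t_m)|\asymp V_m(t_{m+1}-t_m)\asymp\bar\rho_m'/V_m^2 .
\end{gather*}
\end{enumerate}
This is true for $n=0$, with $b_0=0$. By (H3) the $V_m$ grow geometrically, and consequently
\begin{equation}\label{sums}
\sum_{m\le n}(\sigma_m+|b_m|)+\sum_{m<n}|\psi_m-\psi_*|=o(1),\qquad \frac{V_0t_n}{K}\le|Y_n(t_n)|\le KV_nt_n .
\end{equation}
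In particular $\rho_n^{-1/2}\le\sigma_n$. In the four steps below we use local units.

\subsubsection*{Step 1. The length of the excursion}
Let $s$ be the time elapsed since $t_n$, and $\rr=|y_n|$. The bounds on $H_4$ and $C_4$ in~\eqref{apriori}, with (H2) and~\eqref{sums}, give $\dot Y_n=\sqrt2e_n+O(\sigma_n)$ at $s=0$. As long as the triple has size $O((1+s)^{2/3})$, a continuation argument based on~\eqref{apriori} and~\eqref{sums} shows that all other bodies are at distance at least $(\rho_n+s)/K$ from it, and that
\begin{equation}\label{Ydwell}
\dot Y_n=\sqrt2e_n+O(\sigma_n),\qquad Y_n=(\rho_n+\sqrt2s)(e_n+O(\sigma_n)).
\end{equation}
The other bodies then add $O(|x|(\rho_n+s)^{-3})$ to $\ddot x$ and $O((|x|+\rr)(\rho_n+s)^{-3})$ to $\ddot y_n$. So the triple follows $\gamma_1(w^n)$ during any bounded time.

Once it has reached the outgoing tail, we follow it while
\begin{equation}\label{slow}
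\rr\dot\rr^2<8\kappa .
\end{equation}
This implies $\rr=O((1+s)^{2/3})$. Hence $C$ and $E$ vary by
\[
O\Big(\int_0^\infty(1+s)^{4/3}(\rho_n+s)^{-3}\,ds\Big)=O(\sigma_n),
\]
the perturbation of $\ddot y_n$ is $O(\rho_n^{-1}\rr^{-2})$, and~\eqref{radial} still holds. So does~\eqref{integral}, on the way out and on the way back. By~\eqref{gauss} and~\eqref{EC}, while $\rr\ge L/2$ the variation of $h$ is at most $KL^{-3/2}$ and that of $z$ and $\theta$ is $o(1)$. In particular $G$ stays away from zero, and there are no collisions.

Let $2\pi j_n$ be a point of $2\pi\Z$ nearest to $\nu(\bar\rho_n'-\bar\rho_n)/\sqrt2$. We denote by $[\,\cdot\,]$ the truncation of a real number to $[-1,1]$, and we define $\G$ as follows.
\begin{itemize}
\item[(a)] If $\dot\rr$ vanishes before $\rr$ exceeds $2L$, then $\G=-1$.
\item[(b)] If $\rr$ exceeds $2L$ and the orbit comes back to $|E|\rr=L$, with~\eqref{slow} valid throughout, then $\G=[\ell-\hat\ell_2(w^n)-2\pi j_n]$ at the time $s_1$ of return.
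\item[(c)] Otherwise $\G=1$.
\end{itemize}
Here $\ell$ is continued along the orbit from the beginning of the tail. In case (b),~\eqref{EC} gives $h=-1+O(\rr^{-1}+\sigma_n)$. Also $\int\rr^{-1}ds=O(s_1^{1/2})$, by~\eqref{integral} and the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{phase1}
\ell(s_1)=\nu s_1(1+O(\sigma_n))+O(s_1^{1/2}).
\end{equation}

The function $\G$ is continuous. Indeed, case (b) is an open condition, on which $s_1$ is continuous. Near a parameter of type (a), any return takes a bounded time, so $\G=-1$. Near a parameter of type (c) for which~\eqref{slow} always holds, any return takes a very long time, so $\G=1$. Finally, by~\eqref{radial} an orbit on which $\dot\rr$ vanishes has $\rr\dot\rr^2\le4\kappa$. So a parameter for which~\eqref{slow} fails is interior to type (c).

On the face where $g_2>0$ the tail of $\gamma_1$ returns in bounded time, and $\G=-1$. On the opposite face it is hyperbolic, and $\G=1$. Thus $\G$ changes sign with $w_2^n$, and we impose $\G=0$.

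Let $t_n'$ be the time of return and $\rho_n'=|Y_n(t_n')|$. By~\eqref{phase1} and~\eqref{Ydwell}, $\rho_n'=(\rho_n+\bar\rho_n'-\bar\rho_n)(1+O(\sigma_n))$. Therefore
\begin{equation}\label{rhoprime}
|\log(\rho_n'/\bar\rho_n')|\le|b_n|+O(\sigma_n).
\end{equation}

\subsubsection*{Step 2. The entrance to the second arc}
Let $h,z,C$ be the values at $t_n'$, after a scaling by a factor $1+O(\sigma_n)$ which restores $E=-1$. The largest value of $\rr$ in the excursion tends to infinity with $V_0$, so the value of $h$ at that point tends to $-1$. By Step 1,
\[
|h+1|\le KL^{-3/2},\qquad z=z_1^+(w^n)+o(1),\qquad C=C_1(w^n)+o(1).
\]
Hence $\hat h_2-h$, $C-C_2$ and the two components of $z-\hat z_2$ change sign with $w_3^n$, $w_5^n$, $w_6^n$ and $w_7^n$, respectively. We impose that they vanish. Then $\hat h_2<-1+\kappa/(2L)$, so by Lemma~\ref{lem:tail} the point $\hat\gamma_2(w^n)$ has $\rr=L$. Consequently the state of the triple at $t_n'$ is $\hat\gamma_2(w^n)$, up to a rotation and a scaling.

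\subsubsection*{Step 3. Aiming}
We now count $s$ from $t_n'$. The triple follows $\gamma_2(w^n)$ until $|y_n|=L$ on its outgoing tail. Let $\mathsf d=\min(|y_n|,|y_{n+1}|)$. Afterwards, while $\mathsf d\ge L/K$, the quantities $\ddot y_n$, $\ddot Y_n$ and $F$ are bounded by $K\mathsf d^{-2}$ plus the attraction of the spectators, whose integral is $O(\sigma_n)$. By a continuation argument, $\dot y_n$, $\dot Y_n$, $h$, $G$ and $\ee$ vary by $o(1)$. Since $\psi_*>\chi$ and $\delta$ is small,~\eqref{wedge} shows that $|y_{n+1}|$ starts decreasing.

Let $E',C'$ be the energy and angular momentum of the triple $n+1$. We stop at the first time $s_2\asymp\rho_n'$ at which either $|E'y_{n+1}|=L$ or $|y_{n+1}|$ ceases to decrease.

Let $u$ be the value of $\dot y_n$ when $|y_n|=|y_{n+1}|$, and define $\psi_n$ by $|u|=\sqrt2\tan\psi_n$. The velocities and $h$ differ from their values at that moment by $O(\mathsf d^{-1}+\sigma_n)$, and $\int\mathsf d^{-1}ds=O(\log\rho_n')$. Using also $H_4=O(1)$, we get
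\begin{equation}\label{flight}
\begin{gathered}
Y_n=(\rho_n'+\sqrt2s)e_n+O(\sigma_n\rho_n'),\qquad y_n=su+O(\sigma_n\rho_n'),\\
h=-\cos^{-2}\psi_n+O(\mathsf d^{-1}+\sigma_n).
\end{gathered}
\end{equation}
By Lemma~\ref{lem:tail}, (H2) and Step 1,
\begin{equation}\label{exit}
-\cos^{-2}\psi_n=h_*^++g_4(w^n)+o(1),\qquad \arg(\bar e_nu)=g_8(w^n)+o(1).
\end{equation}
In particular $\psi_n\in I$.

Consider $[\,|E'|^{1/2}C'-C_1(w^{n+1})\,]$ at time $s_2$. If $|E'|^{1/2}|C'|\le2$, the orbit stops by crossing $|E'y_{n+1}|=L$ transversally. In all other cases the truncation is locally constant. So this function is continuous. By~\eqref{wedge} and~\eqref{flight},
\[
C'=-\rho_n'\big(\sin\chi\cos\chi\ \Im(\bar e_nu)+o(1)\big).
\]
Hence, by~\eqref{exit}, the function changes sign with $w_8^n$. We impose that it vanishes, and we let $t_{n+1}$ be the time corresponding to $s_2$.

Now $y_{n+1}(s_2)=O(1)$. By~\eqref{wedge} and~\eqref{flight} this forces $u=|u|e_n+O(\sigma_n)$. It also gives, up to factors $1+O(\sigma_n)$,
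\begin{equation}\label{kinematics}
\begin{gathered}
s_2=\frac{\rho_n'\sin\chi\cos\psi_n}{\sqrt2\sin(\psi_n-\chi)},\qquad Y_{n+1}(s_2)=\Lambda(\psi_n)\rho_n'e_n,\qquad \dot Y_{n+1}(s_2)=\sqrt2\lambda(\psi_n)e_n,\\
V_{n+1}=\lambda(\psi_n)V_n,\qquad \rho_{n+1}=\Lambda(\psi_n)\lambda(\psi_n)^2\rho_n',\qquad \ell(s_2)=\Phi(\psi_n)\rho_n'.
\end{gathered}
\end{equation}
Since $C'$ is bounded, at time $s_2$ the direction of $y_{n+1}$ is that of $-\dot y_{n+1}$ up to $o(1)$, that is, $e_n+o(1)$. This proves (H2) for $n+1$.

\subsubsection*{Step 4. The entrance to the next stage}
Let $2\pi j_n'$ be a point of $2\pi\Z$ nearest to $\Phi(\psi_*)\bar\rho_n'$. We have $\Phi'>0$ and $\rho_n'/\bar\rho_n'=1+o(1)$. So, by~\eqref{exit} and~\eqref{kinematics}, the function $\ell(s_2)-\hat\ell_1(w^{n+1})-2\pi j_n'$ changes sign with $w_4^n$. We impose that it vanishes. Then
\[
\Phi(\psi_n)\rho_n'=\Phi(\psi_*)\bar\rho_n'(1+O(\sigma_n)).
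\]
By~\eqref{rhoprime}, $|\log\Phi(\psi_n)-\log\Phi(\psi_*)|\le|b_n|+O(\sigma_n)$. By~\eqref{kinematics},
\[
b_{n+1}=\log\frac{\Lambda\lambda^2}{\Phi}(\psi_n)-\log\frac{\Lambda\lambda^2}{\Phi}(\psi_*)+O(\sigma_n).
\]
Now~\eqref{interval} gives the second line of (H3) for $m=n$. The other two lines follow from~\eqref{Ydwell},~\eqref{kinematics} and $\bar\rho_n'\ge2\bar\rho_n$.

At time $t_{n+1}$, in the new local units, the triple $n+1$ has
\[
h=-\cos^{-2}(\psi_n-\chi)+o(1)=h_*^-+o(1),\qquad z=z_2^+(w^n)+o(1).
\]
So $\hat h_1(w^{n+1})-h$ changes sign with $w_1^{n+1}$. By~\eqref{zmatch}, the components of $P_n(z-\hat z_1(w^{n+1}))$ change sign with $w_{10}^n$ and $w_9^{n+1}$. We impose that these three functions vanish. This gives (H1) for $n+1$ and completes the induction.

\subsection{End of the proof of Proposition~\ref{prop:durations}}

No coordinate has been used twice. By Lemma~\ref{lem:miranda} there is a solution of the modified system which goes through all the stages. By (H3) and~\eqref{sums}, $V_n\asymp V_0\lambda_*^n$, $e_n=1+o(1)$ and $t_{n+1}-t_n\asymp D_n$. So the solution is defined on $[t_0,\infty)$.

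We return to the original units. On $[t_n,t_n']$ the first four bodies are at distance at least $V_0t/K$ from $q_c$. On $[t_n',t_{n+1}]$, by~\eqref{flight}, their distance to the line $q_c+\R e_n$ is
\[
O(\sigma_n|Y_n(t_n')|)=O(\sigma_nV_nt_n')=t\,o(1).
\]
By~\eqref{apriori}, each spectator is always farther than $t/2$ from every other body. Hence we have a solution of~\eqref{newton}. Finally, on $[t_n,t_{n+1}]$,
\[
R(t)\asymp|Y_n(t)|\asymp|Y_n(t_n)|+V_n(t-t_n),
\]
and the last line of (H3) gives the stated growth. \qed

\subsection{Convexity of the size. Proof of Theorem~\ref{thm:convex}}

Put the center of mass at the origin and let $|q|\asymp R$ be the mass norm. For a partition $\mathcal P$ of the bodies into $k(\mathcal P)$ clusters, let $\pi_{\mathcal P}$ be the orthogonal projection which moves each body to the center of mass of its cluster. For a small $\varepsilon>0$ define
\[
\mathcal R(q)=\max_{\mathcal P}\,(1+\varepsilon^{k(\mathcal P)})^{1/2}|\pi_{\mathcal P}q|,
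\]
so that $|q|\le\mathcal R(q)\le2|q|$. Let $\mathcal P$ attain the maximum and $k=k(\mathcal P)$. Comparing with the finest partition, and with a partition $\mathcal P'$ obtained by merging two clusters, we get
\[
|q-\pi_{\mathcal P}q|^2\le\varepsilon^k|q|^2,\qquad |\pi_{\mathcal P}q-\pi_{\mathcal P'}q|^2\ge\tfrac18\varepsilon^{k-1}|q|^2 .
\]
If $\varepsilon$ is small, the clusters are thus much smaller than the distances between their centers, and bodies in different clusters are at distance at least $|q|/K$. The internal forces cancel in $\pi_{\mathcal P}\ddot q$. Therefore, at that instant and for large $t$,
\[
\frac{d^2}{dt^2}|\pi_{\mathcal P}q|\ge-|\pi_{\mathcal P}\ddot q|\ge-K|q|^{-2}\ge-\tfrac14t^{-2}.
\]
So at every large time the continuous function $f(t)=\mathcal R(q(t))-\log t$ is touched from below by a smooth function with positive second derivative. Hence $f$ is convex for large $t$, and $f\asymp R$. \qed

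\section{Proofs of the results. Collinear orbits}\label{sec:collinear}

From now on we consider three bodies with $m_3\ge\max(m_1,m_2)$.

\subsection{Blow-up at the Euler configuration}

Consider the Euler configuration with the body $2$ in the middle, and let $r_{ij}$ be its mutual distances. The operator $(\mathcal Bq)_i=\sum_jm_j(q_i-q_j)/r_{ij}^3$ is symmetric for the mass metric on real configurations with center of mass $0$. The Euler configuration is an eigenvector. We call its eigenvalue $\lambda_0$, and the other one $(1+\beta)\lambda_0$. The formula for $\beta$ below is classical~\cite{SM}.

\begin{lemma}
$\beta\ge7/16$. In particular $\omega=\frac14\sqrt{8\beta-1}$ is real and positive.
\end{lemma}

\begin{proof}
Let $r_{12}=a$ and $r_{23}=b$, with $a+b=1$. The eigenvector equation reads
\[
\lambda_0=(m_1+m_2)a^{-3}-m_3(b^{-1}+b^{-2})=(m_3+m_2)b^{-3}-m_1(a^{-1}+a^{-2}).
\]
Since $m_3\ge m_1$, this forces $b\ge1/2$. Since $m_3\ge m_2$, it gives $\lambda_0\le2m_3b^{-3}$. Taking the trace of $\mathcal B$,
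\[
\beta\lambda_0=m_1(1+a^{-1}+a^{-2})+m_3(1+b^{-1}+b^{-2}).
\]
Hence $\beta\ge(b+b^2+b^3)/2\ge7/16$.
\end{proof}

Let $\mathsf e_1,\mathsf e_2$ be the two unit eigenvectors, $\mathsf e_1$ being the Euler configuration with $y>0$. We write $q=(\sqrt\mu\,x,y)\in\C^2$ as
\[
q=re^{\ii\phi}\,\frac{\mathsf e_1+W\mathsf e_2}{\sqrt{1+|W|^2}},\qquad W=W_1+\ii W_2 .
\]
The potential energy is $-U(W)/r$. Dividing lengths and times by the same constant preserves $E$ and multiplies $C$ by a constant, so we may assume $U(0)=1$. At a collinear configuration, the Hessian of $\sum m_im_j/r_{ij}$ is $2\mathcal B$ along the line and $-\mathcal B$ across it. This gives
\[
U=1+\tfrac12\big((2\beta+3)W_1^2-\beta W_2^2\big)+O(|W|^3).
\]
We use McGehee's variables
\[
v=r^{1/2}\dot r,\qquad c=r^{-1/2}C,\qquad \Pi=\Pi_1+\ii\Pi_2=r^{3/2}\dot W,\qquad d\tau=r^{-3/2}dt,
\]
and we put $\|\Pi\|=|\Pi|/(1+|W|^2)$. The energy relation is $\frac12(v^2+c^2+\|\Pi\|^2)-U=rE$, and
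\begin{equation}\label{blowup}
\begin{gathered}
r'=vr,\qquad c'=-\tfrac12vc,\qquad v'=\tfrac12v^2+c^2+\|\Pi\|^2-U,\qquad \phi'=c-\frac{\Im(\bar W\Pi)}{1+|W|^2},\\
W'=\Pi,\qquad \Pi'=-\tfrac12v\Pi-2\ii c\Pi+(1+|W|^2)^2\nabla U+\frac{2\bar W\Pi^2}{1+|W|^2}.
\end{gathered}
\end{equation}

Let $X=(W,\Pi)$. The invariant set $X=0$ consists of the homographic Euler solutions. The \emph{reflection} changes the signs of $W_2,\Pi_2,c,\phi$, and its fixed points are the collinear states. The system is also \emph{reversible}, under $(\tau,v,\phi,W,\Pi)\mapsto(-\tau,-v,-\phi,\bar W,-\bar\Pi)$.

Ignoring $\phi$, there are two rest points $\mathsf E^\pm$, given by $r=c=0$, $X=0$, $v=\pm\sqrt2$. Near them we replace $(W_2,\Pi_2)$ by
\begin{equation}\label{eta}
\eta=W_2-\frac{\ii}{\sqrt2\,\omega}\Big(\Pi_2\pm\frac{\sqrt2}{4}W_2\Big).
\end{equation}
Near $\mathsf E^+$ we take $\log r$ as time and eliminate $v$ by the energy relation. Then
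\begin{equation}\label{local}
\frac{dX}{d\log r}=\mathsf LX+g(X,c,rE),\qquad g(0,\cdot,\cdot)=0,\qquad |D_Xg|\le K(|X|+|c|+|rE|),
\end{equation}
with $g$ analytic. The matrix $\mathsf L$ acts on $\eta$ as multiplication by $-\frac14+\ii\omega$. On $(W_1,\Pi_1)$ its eigenvalues solve $2\lambda^2+\lambda=2\beta+3$. One is larger than $1$ and the other is smaller than $-3/2$. We call $\xi^u,\xi^s$ the corresponding coordinates.

For $E=-1$, the orbits with $r>0$ in the unstable manifold of $\mathsf E^+$ are the collinear \emph{ejection orbits}. They form an analytic one-parameter family. Near any one of them we use as parameter the value $\xi$ of $\xi^u$ at $r=d$, with $d$ small.

\subsection{Ejection orbits with prescribed escape}

\begin{proposition}\label{prop:ejection}
Let $h_*=-1$, or let $h_*<-1$ lie outside a certain countable set. There is a collinear ejection orbit, with parameter $\xi_*$, along which the bodies $2$ and $3$ do not collide and which ends in an outgoing tail with $h^+=h_*$. Moreover, $h^+(\xi)-h_*$ takes both signs in every neighbourhood of $\xi_*$.
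\end{proposition}

\begin{proof}
We reverse time and look for collision orbits. Let $h_1$ be very negative. The regularized collinear states with $y=L_0$, $\dot y<0$ and $h_1\le h\le-1+\kappa/(2L_0)$ form an annulus, with angle $\vartheta=2\arg(d\zeta/d\hat t+\ii\zeta)$. Along an orbit, $\vartheta\in2\pi\Z$ exactly at the collisions of $1$ and $2$. By Lemma~\ref{lem:tail}, $h^-$ is continuous on the annulus, smaller than $h_1+1$ on one boundary circle and larger than $-1$ on the other.

While $q_2<q_3$ we have $\ddot y<0$, so each of these orbits reaches $q_2=q_3$ in finite time. Let $\Sigma$ be the set of points for which this first contact is a triple collision. Outside $\Sigma$ it is a binary collision with $x\ne0$, and this persists under perturbation. So $\Sigma$ is closed. On its complement the initial angle has a continuous real determination, namely the one whose continuation lies in $(0,2\pi)$ just before the contact. Hence $\Sigma$ meets every essential loop, and therefore contains a continuum joining the two boundary circles.

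We claim that $\Sigma$ is locally an analytic curve, parametrized by $\xi$. Every collinear orbit ending in triple collision tends to $\mathsf E^-$~\cite{McG74}. Let $p\in\Sigma$, and follow its orbit until it is very close to $\mathsf E^-$. The orbit of a nearby $p'\in\Sigma$ is then also very close to $\mathsf E^-$. Afterwards $r\le Ky$ remains small, so $r^2$ is convex in $t$ by the Lagrange--Jacobi identity, and $v<0$. The function
\[
\Psi=\tfrac12v^2+r=U-\tfrac12\|\Pi\|^2,\qquad \Psi'=\tfrac12v\|\Pi\|^2,
\]
then decreases to $1$. Thus $\Psi-1$ and $\int\|\Pi\|^2d\tau$ remain very small. Since $U-1\asymp W_1^2$, leaving a fixed neighbourhood of $\mathsf E^-$ would require $\|\Pi\|\ge1/K$ during a time $1/K$. So the orbit of $p'$ is on the local stable manifold. Conversely, nearby orbits on that manifold come from points of $\Sigma$. This proves the claim.

It follows that $\Sigma$ contains an analytic curve joining the boundary circles, along which $h^-$ takes every value in $[h_1+1,-1]$. A real function on an interval has only countably many local extreme values. Letting $h_1\to-\infty$ along a sequence, we obtain the assertion for $h_*<-1$.

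For $h_*=-1$ we use that the parabolic orbits form an analytic surface. Let us recall why, for outgoing ones. Put $u_\pm=(2\kappa/y)^{1/2}\pm\dot y$, eliminate $h$ by the energy relation and take $\vartheta$ as time. The period map is analytic near $u=0$ and has the form
\[
u_\pm\mapsto u_\pm\mp a(u_++u_-)^3u_\pm+O(|u|^5),\qquad a>0 .
\]
For such a map, the points which stay in a small sector around the positive $u_+$-axis and tend to $0$ form the graph of a function which is analytic for $u_+>0$. This is~\cite[Theorem 1]{McG73}; see also~\cite[Section 2]{BFM}. By Lemma~\ref{lem:tail} and~\eqref{EC}, parabolic tails lie in that sector when $y$ is large.

On our curve, the set $\{h^-=-1\}$ is thus locally the zero set of an analytic function. It is not the whole curve, so it is finite. At one of its points $h^-+1$ changes sign.
\end{proof}

\section{Proofs of the results. Small angular momentum}\label{sec:planar}

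For $E=-1$ and $C\to0$, the Euler solution approaches a cycle between $\mathsf E^-$ and $\mathsf E^+$. This cycle consists of the parabolic Euler solution, which contains the pericenter, and the homothetic one, which contains the apocenter. We study the pieces separately and then join them. Throughout,
\[
\alpha\equiv-2\omega\log C\pmod{2\pi}.
\]

\subsection{The passage near the rest points}

We use a boundary value problem of Shilnikov type~\cite{Shilnikov}. A solution of~\eqref{local} is called small if $X$ stays in a fixed small neighbourhood of $0$.

\begin{lemma}\label{lem:passage}
There is $d_1>0$ such that the following holds for every small $d>0$, all $\pp\in\R\times\C$ and $\xi\in\R$ with $|\pp|,|\xi|\le d_1$.
\begin{enumerate}
\item For $E=0$ and $C>0$ there is a unique small solution on $c\le d$ with $(\xi^s,\eta)=\pp$ at $c=d$. As $r\to\infty$, the angle $\phi$ converges, $(W_1,\Pi_1)=O(r^{-1/2})$, and $\eta\,(r/C^2)^{1/4-\ii\omega}$ has a limit $\sa^+(\pp)$.
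\item For $E=-1$ and $C=0$, the ejection orbit is the unique small solution on $r\le d$ with $\xi^u=\xi$ at $r=d$. For each $\bb\in\C$, the linearized equation for $\eta$ along it has a unique solution with $\eta\,r^{1/4-\ii\omega}\to\bb$ as $r\to0$. Its value at $r=d$ is $Q(\xi)\bb$, with $Q(\xi)$ real-linear and invertible.
\item For $E=-1$ and small $C>0$ there is a unique small solution on $C^2/d^2\le r\le d$ with both boundary conditions. As $C\to0$, its initial value of $X$ and its increment of $\phi$ tend to those in (1). Its final value of $X$ tends to that in (2), and at the final point
\[
C^{-1/2}\eta-Q(\xi)\,e^{\ii\alpha}\sa^+(\pp)\to0 .
\]
\end{enumerate}
These objects are analytic in $(\pp,\xi)$ and continuous in $C$. The limits hold in the $C^1$ topology with respect to $(\pp,\xi)$.
\end{lemma}

\begin{proof}
We allow complex values of the real coordinates of $\pp$, $\xi$ and $X$. Convergence of derivatives will then follow from Cauchy's estimates.

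Let $s=\log r\in[s_1,s_2]$. Integrate $(\xi^s,\eta)$ forward from $s_1$ and $\xi^u$ backward from $s_2$. This turns~\eqref{local} into an integral equation with kernel bounded by $Ke^{-|s-s'|/4}$. For small $d_1$ and $d$ it is a contraction on a small ball in the supremum norm. It is also a contraction in the norm with weight
\[
\varpi(s)=e^{-(s-s_1)/8}+e^{-(s_2-s)/8}.
\]
We get a unique small solution, analytic in the data, with $|X|+c+|rE|\le K\varpi$. The same holds for $s_2=\infty$ in (1), and for $s_1=-\infty$ in (2). By compactness and uniqueness, the solution in (3) converges to the other two on intervals of bounded length at its two ends.

By the reflection symmetry, the $\eta$-component of $g$ vanishes for $\eta=0$, $c=0$. So it is bounded by $K(\varpi|\eta|+c)$. Since $(r/C^2)^{1/4}=c^{-1/2}$, the function $\sa(s)=\eta\,(r/C^2)^{1/4-\ii\omega}$ satisfies
\[
|d\sa/ds|\le K\varpi|\sa|+Kc^{1/2}.
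\]
Hence $\sa$ is bounded uniformly in $C$, and its variation on $[s_1+T,s_2-T]$ is $O(e^{-T/8})$. This gives the limit $\sa^+$ in (1). The same estimate for the linearized equation gives (2).

Near $s_2$, the function $C^{-1/2}\eta$ is bounded and solves an equation which tends to the linearized one, because $C^{-1/2}c\to0$. Since $C^{-1/2}\eta\,r^{1/4-\ii\omega}=e^{\ii\alpha}\sa(s)$, we obtain the last limit in (3). The assertions on $\phi$ follow by dominated convergence from $|\phi'|\le c+K|\eta|\le Kc^{1/2}$.

Finally, in (1) we have $X=O(r^{-1/8})$, so $g=O(r^{-1/4})$. The equations for $\xi^u,\xi^s$ and the bound on $\sa$ give $X=O(r^{-1/4})$. Then $g$, and with it $(W_1,\Pi_1)$, is $O(r^{-1/2})$.
\end{proof}

By reversibility there is a corresponding statement near $\mathsf E^-$, with $\omega$ and $\alpha$ replaced by $-\omega$ and $-\alpha$ in the exponents. We denote its amplitude by $\sa^-$.

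\subsection{The pericenter}

On the parabolic Euler solution we take as time the angle $\varphi\in(0,2\pi)$ swept since $t=-\infty$. Then $d\varphi=c\,d\tau$ and $c^2=1-\cos\varphi$. By~\eqref{blowup}, the linearized equation for $(W_1,W_2)$ is
\begin{equation}\label{linear}
(1-\cos\varphi)(u_1''-2u_2')=(2\beta+3)u_1,\qquad (1-\cos\varphi)(u_2''+2u_1')=-\beta u_2 .
\end{equation}
This is the equation of~\cite{MeS} for eccentricity $1$. The point $\varphi=0$ is a regular singular point. Its exponents are $p$, $1-p$ and $\frac12\pm2\ii\omega$, where $p(p-1)=4\beta+6$ and $p>3$. The complex solutions which are bounded as $\varphi\to0$ are spanned by
\[
u^0=\varphi^p\big(1+O(\varphi),\,O(\varphi)\big),\qquad u^\pm=\varphi^{1/2\pm2\ii\omega}\big(O(\varphi),\,1+O(\varphi)\big),
\]
where the factors in parentheses are holomorphic. The next lemma is the main non-degeneracy condition. Conditions of this type appear in~\cite{MSS}.

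\begin{lemma}\label{lem:nondeg}
The solution $u^0$ is unbounded as $\varphi\to2\pi$.
\end{lemma}

\begin{proof}
We continue the solutions to $\Im\varphi>0$. Put $\zeta=e^{\ii\varphi}$, $D=\zeta\,d/d\zeta$ and $v_\pm=u_1\pm\ii u_2$. Equation~\eqref{linear} becomes
\[
D(D\pm2)v_\pm=\frac{\zeta}{(1-\zeta)^2}\big((\beta+3)v_\pm+3(\beta+1)v_\mp\big).
\]
Its only singular points are $0,1,\infty$, and they are regular. The exponents at $0$ and at $\infty$ are $0,0,2,-2$.

We first show that
\begin{equation}\label{noteigen}
u^0(\varphi+2\pi)\ \text{ is not a multiple of }\ u^0(\varphi).
\end{equation}
Otherwise the factor would be $1$, since the exponents at $\zeta=0$ are integers. Then $u^0$ would be meromorphic in $|\zeta|<1$, with at most a double pole at $0$. The function $\zeta^2(1-\zeta)^{-p-1}u_2^0$ would be holomorphic in the disc and near $\zeta=1$, hence entire. At infinity it is $O(|\zeta|^{3-p}\log^3|\zeta|)$, so it would vanish identically. By~\eqref{linear}, $u_1^0$ would then be constant, which is false.

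Next we look for power series solutions at $\zeta=0$. The constant terms of $v_\pm$ and the coefficient of $\zeta^2$ in $v_-$ are subject to a single linear condition, which appears at order two. They determine all other coefficients, and the series converge. So the holomorphic solutions form a space of dimension at least two. It contains a non-zero solution of the form
\[
u=a_0u^0+a_+u^++a_-u^- .
\]
This solution is $2\pi$-periodic in $\varphi$, so it is also bounded as $\varphi\to2\pi$. By~\eqref{noteigen}, $(a_+,a_-)\ne(0,0)$.

The Hermitian form $J(u)=\Im(\bar u_1u_1'+\bar u_2u_2'-2\bar u_1u_2)$ is constant on $(0,2\pi)$ for every solution. We evaluate it as $\varphi\to0^+$ and, by periodicity, as $\varphi\to0^-$ after half a turn around $0$. This gives
\[
\frac{J(u)}{2\omega}=|a_+|^2-|a_-|^2=e^{4\pi\omega}|a_-|^2-e^{-4\pi\omega}|a_+|^2 .
\]
Hence $|a_+|\ne|a_-|$, and $u,\bar u,u^0$ span the solutions bounded at $0$.

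Suppose that $u^0$ were bounded at $2\pi$. Then the solutions bounded at $0$ and those bounded at $2\pi$ would form the same space. The kernel of $J$ on this space is spanned by $u^0$. For the same reason it is spanned by the solution with exponent $p$ at $2\pi$, which is $u^0(\varphi-2\pi)$. This contradicts~\eqref{noteigen}.
\end{proof}

\begin{proposition}\label{prop:peri}
Let $E=0$ and $C=1$. The orbits of Lemma~\ref{lem:passage}(1), and their counterparts near $\mathsf E^-$, cut $\{v=0\}$ in two hypersurfaces which are transversal at $X=0$. Both $\sa^-$ and $\sa^+$ are local coordinates on the intersection. The map $S:\sa^-\mapsto\sa^+$ is analytic, fixes $0$ and preserves the area form. The total increment of $\phi$ is $2\pi+\Delta(\sa^-)$, where
\begin{equation}\label{precession}
\Delta(\sa)=-\sqrt2\,\omega^2\big(|\sa|^2+|S(\sa)|^2\big)+O(|\sa|^3).
\end{equation}
\end{proposition}

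\begin{proof}
The two tangent spaces consist of the solutions of~\eqref{linear} bounded at $2\pi$ and at $0$, respectively. The kernel of $d\sa^-$ is spanned by $u^0$. By Lemma~\ref{lem:nondeg}, the hypersurfaces are transversal and $d\sa^-$ is injective on the intersection. By reversibility, so is $d\sa^+$.

For the rest we use the scaling symmetry. On a family of solutions, the $1$-form
\[
\Theta=2\langle q,d\dot q\rangle+\langle\dot q,dq\rangle
\]
has time derivative $3\,dE$, and its value on the vector field is $2E$. On our family, therefore, it does not depend on the section where it is evaluated. On a section where $r$ is constant,
\[
\Theta=2\sqrt r\,dv-d\phi-\frac{\Im(\bar W\,dW)}{1+|W|^2}-\sqrt r\,\frac{\Re(\bar\Pi\,dW)}{(1+|W|^2)^2},\qquad v^2=2U-\|\Pi\|^2-\frac1r .
\]
Let $t\to\pm\infty$, and call $\phi^\pm$ the limits of $\phi$. By Lemma~\ref{lem:passage}(1),
\[
\Theta=-d\phi^\pm-\lim\sqrt r\,\Big(\pm\frac1{\sqrt2}\,d(\beta W_2^2+\Pi_2^2)+\Pi_2\,dW_2\Big).
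\]
Substituting~\eqref{eta} and $\beta=2\omega^2+1/8$, we find
\[
\Theta=-d\phi^\pm\mp\sqrt2\,\omega^2\,d|\sa^\pm|^2-\frac{\omega}{\sqrt2}\,\Im\big(\overline{\sa^\pm}\,d\sa^\pm\big).
\]
Equating the exterior derivatives of the two expressions shows that $S$ preserves the area form. Then $DS(0)$ preserves $\Im(\bar\sa\,d\sa)$, so the last terms of the two expressions differ by $O(|\sa^-|^2)$. Equating the expressions and integrating gives~\eqref{precession}.
\end{proof}

\subsection{The apocenter}

The homothetic solution is $r=\cosh^{-2}s$, $v=-\sqrt2\tanh s$, with $s=\tau/\sqrt2$. Along it, the linearized equations for $W_1$ and $W_2$ decouple. A solution of the second one has an amplitude $\bb$ at ejection, as in Lemma~\ref{lem:passage}(2). We denote by $B\bb$ its amplitude at collision.

\begin{lemma}\label{lem:apo}
In the collinear problem, the ejection orbits and the collision orbits meet transversally along the homothetic solution. The real-linear map $B$ has determinant $1$ and is not a rotation.
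\end{lemma}

\begin{proof}
For the linearized equation, $(\sqrt r\,W_1\Pi_1)'=\sqrt r\,(\Pi_1^2+(2\beta+3)W_1^2)$. So at $v=0$ the tangent to the ejection orbits has $W_1\Pi_1>0$, and the tangent to the collision orbits has $W_1\Pi_1<0$.

The function $u=r^{1/4}W_2$ satisfies
\[
\frac{d^2u}{ds^2}+\Big(4\omega^2+\frac{3}{4\cosh^2s}\Big)u=0 .
\]
Up to constant phases, the two amplitudes are the numbers $\bb_\pm$ such that $u-\Re(\bb_\pm e^{2\ii\omega s})\to0$ as $s\to\pm\infty$. Conservation of the Wronskian gives $\det B=1$. The solution asymptotic to $e^{2\ii\omega s}$ at $+\infty$ is
\[
e^{2\ii\omega s}\,{}_2F_1\big(-\tfrac12,\tfrac32;1-2\ii\omega;\tfrac12(1-\tanh s)\big).
\]
By Gauss's connection formula, its coefficient of $e^{-2\ii\omega s}$ at $-\infty$ is
\[
\frac{\Gamma(1-2\ii\omega)\,\Gamma(2\ii\omega)}{\Gamma(-1/2)\,\Gamma(3/2)}\ne0 .
\]
Hence $B$ is not complex-linear.
\end{proof}

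In the limit $C\to0$, one turn near the Euler solution will be described by the area preserving map
\[
F_\alpha(\bb)=B\big(e^{\ii\alpha}S(e^{\ii\alpha}\bb)\big).
\]
Let $\mathsf M_\alpha=DF_\alpha(0)$.

\begin{lemma}\label{lem:edge}
There are values $\alpha_0$ near which $\mathsf M_\alpha$ is conjugate to a rotation of angle $\Omega(\alpha)$, with $\Omega(\alpha_0)/2\pi$ irrational and $\Omega'(\alpha_0)\ne0$. They can be chosen so that the invariant ellipses of $\mathsf M_{\alpha_0}$ have an arbitrarily large ratio of axes.
\end{lemma}

\begin{proof}
Write $DS(0)\sa=S_1\sa+S_2\bar\sa$ and $B\bb=B_1\bb+B_2\bar\bb$. Then $|S_1|^2-|S_2|^2=|B_1|^2-|B_2|^2=1$, $B_2\ne0$, and
\[
\tfrac12\operatorname{tr}\mathsf M_\alpha=\Re(B_1S_1e^{2\ii\alpha})+\Re(B_2\bar S_2).
\]
We have $|B_1S_1|>\max(1,|B_2S_2|)$. So the range of this function contains $0$ and has length larger than $2$. Hence the function crosses $1$ or $-1$ with non-zero derivative at some $\alpha_1$.

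The trace is critical at $\pm\mathrm{Id}$ in $SL(2,\R)$. Therefore $\mathsf M_{\alpha_1}$ is a non-trivial Jordan block, and it preserves no ellipse. On one side of $\alpha_1$ the matrices are elliptic, with $\Omega'\ne0$, and the ratio of axes of their invariant ellipses must tend to infinity as $\alpha\to\alpha_1$.
\end{proof}

\subsection{Joining the pieces}

Fix two orbits given by Proposition~\ref{prop:ejection}, with parameters $\xi_*^-$ and $\xi_*^+$. We reverse time in the first one. We denote by $h^\pm(\xi^\pm)$ the limits of $h$ along the nearby collinear orbits, and we take $d$ so small that Lemma~\ref{lem:passage} applies to them.

\begin{proposition}\label{prop:glue}
There are invertible real-linear maps $T^\pm:\C\to\R^2$, closed sets $\mathcal L^\pm\subset\R^2$ which are countable unions of lines through $0$, and a disc $\mathcal D\subset\C$ centered at $0$, with the following property.

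Let $k\ge1$, and let $\mathcal K$ be a compact set of pairs $(\bb,\alpha)$ such that
\[
F_\alpha^j(\bb)\in\mathcal D\quad(0\le j<k),\qquad T^-\bb\notin\mathcal L^-,\qquad T^+F_\alpha^k(\bb)\notin\mathcal L^+ .
\]
For every large integer $l$ there is a continuous family of regular arcs with $C=e^{-(\alpha+2\pi l)/(2\omega)}$, parametrized by $(\bb,\alpha)\in\mathcal K$ and by $\xi^\pm$ in fixed neighbourhoods of $\xi_*^\pm$. As $l\to\infty$, their limits $h^\pm$ tend uniformly to $h^\pm(\xi^\pm)$. As $l\to\infty$ and $\xi^\pm\to\xi_*^\pm$, uniformly on $\mathcal K$,
\[
\frac{z^-}{\sqrt C}\to T^-\bb,\qquad \frac{z^+}{\sqrt C}\to T^+F_\alpha^k(\bb),\qquad
\theta^+-\theta^-\to\sum_{j=0}^{k-1}\Delta\big(e^{\ii\alpha}F_\alpha^j(\bb)\big)\pmod{2\pi}.
\]
\end{proposition}

\begin{proof}
We will use the following consequence of the reflection symmetry. Near a compact piece of a regularized collinear orbit, the flow modulo rotations acts linearly on the variables which are odd under the reflection, up to a quadratic error. If initially $\eta=O(\sqrt C)$, the contribution of the odd variable $C$ is negligible compared with $\sqrt C$.

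\emph{The $k$ turns.} Take $2k$ solutions given by Lemma~\ref{lem:passage}(3), alternately near $\mathsf E^-$ and $\mathsf E^+$. Call their data $(\pp_j^-,\xi_j^-)$ and $(\pp_j^+,\xi_j^+)$, $1\le j\le k$, with $\xi_1^-=\xi^-$ and $\xi_k^+=\xi^+$. We continue all their ends, except the first and the last, to the section $v=0$. For data near $0$ this takes a bounded time $\tau$. We impose
\begin{itemize}
\item $\sa^-(\pp_1^-)=e^{\ii\alpha}\bb$;
\item equality of the two values of $X$ at each of the $k$ pericenters;
\item equality of the two values of $(W_1,\Pi_1)$, and of those of $C^{-1/2}(W_2,\Pi_2)$, at each of the $k-1$ apocenters.
\end{itemize}
These are $8k-2$ real equations in as many unknowns. Their solutions are orbits, up to a rotation.

By Lemma~\ref{lem:passage} the equations converge in $C^1$ as $l\to\infty$. In the limit, by Proposition~\ref{prop:peri}, the equations at the $j$-th pericenter determine $\pp_j^\pm$ in terms of $\sa_j^-=\sa^-(\pp_j^-)$, and give $\sa_j^+=S(\sa_j^-)$. By Lemma~\ref{lem:apo}, those at the next apocenter give $\xi_j^+=\xi_{j+1}^-=0$ and then $e^{-\ii\alpha}\sa_{j+1}^-=B(e^{\ii\alpha}\sa_j^+)$. So the limit system is block triangular with invertible blocks, and its solution has $\sa_{j+1}^-=e^{\ii\alpha}F_\alpha^j(\bb)$.

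For large $l$, the implicit function theorem gives a unique nearby solution, which is continuous in the parameters. By Lemma~\ref{lem:passage}(3), its increment of $\phi$ tends to $\sum_j(2\pi+\Delta(\sa_j^-))$.

\emph{The ends.} We treat the outgoing end; the other one follows by reversibility. The final point converges to the ejection orbit with parameter $\xi^+$, and $C^{-1/2}\eta$ converges there to $Q(\xi^+)B^{-1}F_\alpha^k(\bb)$. On collinear orbits $\theta=\phi$ is constant. The assertions on $h^+$ and $\theta^+$ thus follow from the continuity in Lemma~\ref{lem:tail}.

Along the ejection orbit $\xi_*^+$, the odd tangent vectors with $dC=0$ form a plane, which the linearized flow transports isomorphically. In the frame where $y>0$, the differentials of $\Im\zeta$ and $\Im d\zeta/d\hat t$ are coordinates on this plane. At the points of the tail with $x\ne0$, so are the two components of $dz$. Hence, after any fixed large regularized time, $z/\sqrt C$ converges to a linear function of $F_\alpha^k(\bb)$, which is invertible if $x\neq0$ there. By Lemma~\ref{lem:tail}, these linear functions converge to an invertible map $T^+$ as that time tends to infinity, and $z^+/\sqrt C$ has the stated limit.

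\emph{Collisions.} During the $k$ turns $X$ is small and there are none. At each binary collision of the ejection orbit, the differential of $G=2\,\Im(\bar\zeta\,d\zeta/d\hat t)$ is a non-zero linear form on the odd plane. Its kernel corresponds to a line in the plane of $z^+$. By Lemma~\ref{lem:tail}, these lines converge to the line where the first component of $z^+$ vanishes. Let $\mathcal L^+$ be the union of all these lines, including the limit one.

Suppose that the limit of $z^+/\sqrt C$ lies in a compact set disjoint from $\mathcal L^+$. By Lemma~\ref{lem:tail}, $G/\sqrt C$ is bounded away from zero on the tail beyond a fixed distance. Before that distance the ejection orbit has finitely many collisions, and $G/\sqrt C$ is bounded away from zero near each of them. Since $G=0$ at a collision, the arc is regular.
\end{proof}

\subsection{Many turns. Proof of Theorem~\ref{thm:three}}\label{sec:proofthree}

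We apply Proposition~\ref{prop:glue} twice. For the first arc we take the collinear orbits with limits $h_*^-$ and $-1$, and one turn. For the second one we take those with limits $-1$ and $h_*^+$, and a large number $k$ of turns. We call $T_j^\pm$ and $\mathcal L_j^\pm$, $j=1,2$, the resulting objects.

Let $\alpha_0$ be given by Lemma~\ref{lem:edge}, and let $\E$ be the invariant ellipse of $\mathsf M=\mathsf M_{\alpha_0}$ of area $1$. We define
\[
T^-=T_1^-\mathsf M^{-1}(T_1^+)^{-1}T_2^-,\qquad T^+=T_2^+,\qquad \E^\pm=T^\pm\E .
\]
The maps $T^\pm$ and their inverses are bounded independently of $\alpha_0$. So we can choose $\alpha_0$ such that the semi-axes of $\E^\pm$ are as required. Let $Z^+=\E^+\cap\mathcal L_2^+$. Let $Z^-$ be the set of points $T^-\bb$, with $\bb\in\E$, such that $T^-\bb\in\mathcal L_1^-$ or $T_2^-\bb\in\mathcal L_1^+\cup\mathcal L_2^-$. Both sets are closed and countable.

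For $\alpha$ near $\alpha_0$ there are no resonances of order at most four. By Birkhoff's normal form~\cite{SM}, there is a complex coordinate $\zeta$, depending analytically on $\alpha$, in which $F_\alpha$ reads
\[
\zeta\mapsto e^{\ii(\Omega(\alpha)+\Omega_1(\alpha)|\zeta|^2)}\zeta+O(|\zeta|^4),\qquad \Omega_1(\alpha)\in\R .
\]
We scale it so that $\bb=P\zeta+O(|\zeta|^2+|\alpha-\alpha_0||\zeta|)$, where the linear map $P$ sends the unit circle onto $\E$. By~\eqref{precession},
\begin{equation}\label{quadratic}
\Delta(e^{\ii\alpha}\bb)=-a_0|\zeta|^2-\Re(a_1\zeta^2)+O(|\zeta|^3+|\alpha-\alpha_0||\zeta|^2),\qquad a_0>0 .
\end{equation}
Write $p^\pm=T^\pm Pe^{\ii\vartheta^\pm}$, with $\vartheta^\pm$ real and continuous. Let $\varsigma>0$ be small and $\epsilon_k=(2\pi/(a_0k))^{1/2}$. For the second arc we take the point $\bb$ with coordinate $\zeta_0$, and the value $\alpha$, given by
\[
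\zeta_0=\epsilon_k(1-\varsigma w_8)\,e^{\ii\vartheta^-(w_9)},\qquad
\alpha=\alpha_0+\frac{\vartheta^+(w_{10})-\vartheta^-(w_9)-\Omega_{[k]}-k\Omega_1(\alpha_0)|\zeta_0|^2}{k\,\Omega'(\alpha_0)} .
\]
Here $\Omega_{[k]}\in[0,2\pi)$ is congruent to $k\Omega(\alpha_0)$. Note that $\alpha-\alpha_0=O(1/k)$.

Let $\zeta_j$, $j\le k$, be the iterates. In each step the modulus changes by $O(k^{-2})$, so $|\zeta_j|=|\zeta_0|(1+O(k^{-1/2}))$. The argument increases in each step by $\Omega(\alpha)+\Omega_1(\alpha_0)|\zeta_0|^2+O(k^{-3/2})$. By the choice of $\alpha$,
\begin{equation}\label{last}
\zeta_k=\epsilon_k\big((1-\varsigma w_8)\,e^{\ii\vartheta^+(w_{10})}+O(k^{-1/2})\big).
\end{equation}
Summing the relations $\zeta_{j+1}^2=e^{2\ii\Omega(\alpha_0)}\zeta_j^2+O(k^{-2})$ gives $\sum_{j<k}\zeta_j^2=O(1/k)$. By~\eqref{quadratic}, the total precession is
\begin{equation}\label{turn}
\sum_{j<k}\Delta\big(e^{\ii\alpha}F_\alpha^j(\bb)\big)=-2\pi(1-\varsigma w_8)^2+O(k^{-1/2}).
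\end{equation}

For the first arc we take the same integer $l$, and
\[
\alpha'=\alpha-w_5/k,\qquad \bb'=\mathsf M^{-1}(T_1^+)^{-1}\big(T_2^-P\zeta_0+\varsigma\epsilon_k(w_6,w_7)\big).
\]
Its precession is $O(1/k)$, and $F_{\alpha'}(\bb')=\mathsf M\bb'+O(1/k)$. If $\varsigma$ is small and $k$ is large, the hypotheses of Proposition~\ref{prop:glue} hold for both arcs, by the definition of $Z^\pm$.

There remain four parameters $\xi$, one for each end of the two arcs. By Proposition~\ref{prop:ejection}, each of them can range over a segment, as close as we wish to its value $\xi_*$, at whose ends $h^\pm(\xi)-h_*$ has opposite signs. We parametrize these segments by $w_1,\dots,w_4$. Then, for large $l$, the function $g_i$ is small and changes sign with $w_i$ for $i\le4$. The same is true for $i=5$, since $C_1=C_2e^{w_5/(2\omega k)}$.

Put $\epsilon_{k,l}=\epsilon_ke^{-(\alpha_0+2\pi l)/(4\omega)}$. By Proposition~\ref{prop:glue},~\eqref{last} and~\eqref{turn},
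\begin{gather*}
z_1^-/\epsilon_{k,l}=p^-(w_9)+O(\varsigma)+o(1),\qquad z_2^+/\epsilon_{k,l}=p^+(w_{10})+O(\varsigma)+o(1),\\
(g_6,g_7)/\epsilon_{k,l}=\varsigma(w_6,w_7)+o(1),\qquad g_8=4\pi\varsigma w_8-2\pi\varsigma^2w_8^2+o(1).
\end{gather*}
Here $o(1)$ is as small as we wish if we take $k$ large, then the four segments close to the values $\xi_*$, and then $l$ large. Choosing $\varsigma$ small first, we obtain the conclusions of the theorem for $\epsilon=\epsilon_{k,l}$, with $\delta/2$ in place of $\delta$.

These choices can be made simultaneously for the finitely many $k$ in an interval $[k_0,2e^{\pi/\omega}k_0]$, with $k_0$ large. Every sufficiently small $\epsilon$ is within a factor $1+1/k_0$ of some $\epsilon_{k,l}$ with $k$ in this interval and $l$ large. This proves the theorem. \qed

\end{document}
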